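\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\ind}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\gep}{\varepsilon}
\newcommand{\gl}{\lambda}
\newcommand{\gs}{\sigma}
\newcommand{\Sp}{S_{\mathrm{pin}}}
\newcommand{\Trel}{T_{\mathrm{rel}}}
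\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title[Bubbles on a sticky substrate in every dimension]{Metastability and nucleation of bubbles on a sticky substrate in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the corner-flip dynamics of a $d$-dimensional interface which lies above an attractive wall and is lifted by a weak force. For $d=1$, Lacoin and Yang found the exponential growth rate of the relaxation time using the renewal structure of the contact set. We solve this problem in every dimension and for every pinning strength. In a domain of size $N$, with a force $\sigma/N$, the relaxation time is $\exp((E+o(1))N^d)$, where $E$ is the largest well depth of a macroscopic free boundary functional. A similar formula holds for each of the following eigenvalues. In the whole localized regime of the pinning parameter, the dynamical transition occurs at a strictly smaller force than the static one.

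We also determine the lifetime of the pinned phase on the infinite lattice. Under a field $h\to0$, the interface leaves the wall at time $\exp\big((\frac{\Gamma}{d+1}+o(1))h^{-d}\big)$, where $\Gamma$ is the free energy of the critical Winterbottom bubble.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper is about the time that a random interface needs to peel off an attractive wall. The interface is the graph of a function $\xi:\Z^d\to\Z_+$ which changes by exactly one along each edge. It moves by flipping its local extrema, and two forces act on it:
\begin{itemize}
\item[(A)] each contact with the wall multiplies the weight of $\xi$ by $\gl$;
\item[(B)] a small field $h$ multiplies the weight by $\exp(h\sum_x\xi_x)$.
\end{itemize}
A bubble of diameter $\ell$ loses an amount of order $\ell^d$ in pinning free energy and gains $h\ell^{d+1}$ from the field. The two effects compete at the scale $\ell\asymp1/h$, where one expects metastability.

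\medskip

For $d=1$, the dynamics with (A) alone was analyzed by Caputo, Martinelli and Toninelli \cite{CMT}. Motivated by the wetting of grooved surfaces, Lacoin and Teixeira \cite{LT} showed that elevated boundary conditions make it metastable. Lacoin and Yang \cite{LY} combined (A) and (B) on a segment of length $2N$, with $h=\gs/N$. They found the static and dynamical phase diagrams, the relaxation time up to polynomial factors, and an exponential law for the exit from the metastable state. Their work is our starting point. Both \cite{LT} and \cite{LY} cut the path at its contacts with the wall, which gives independent pieces and reduces a bubble to its two endpoints.

\medskip

Nothing of this kind is available for a surface, which is the physically relevant case. At equilibrium, large deviations without pinning are well understood \cite{CKP,She,KMT}, and free boundary problems have been derived for some pinned real-valued fields \cite{BI,FS,BCF}. For the dynamics, exponentially slow mixing is known for the low temperature solid-on-solid model above a wall \cite{CLMST}, with different constants in the upper and lower bounds. We know of no published result giving the exact rate for a pinned interface in dimension $d\ge2$.

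\medskip

Our first result is an Arrhenius law in all dimensions. For general domains and boundary conditions, the exponential rate of each of the first eigenvalues of the generator is a well depth of the equilibrium rate functional. Formulas of this type are classical for finite chains and diffusions at vanishing temperature \cite{HS,HKS}. Here the temperature is fixed, and a macroscopic profile stands for exponentially many configurations. One has to exclude barriers which are invisible at the macroscopic scale, without knowing the mixing properties of either the free or the pinned surface. We do so by showing that every thin neighborhood of a profile relaxes in time $e^{o(N^d)}$. The proof combines the encoding of canonical paths of Jerrum and Sinclair \cite{JS}, cluster swapping in the spirit of Sheffield \cite{She}, and a sweep along tilted level sets of the profile, which takes care of the hard constraint on gradients.

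\medskip

Our second result concerns the infinite lattice, where a supercritical bubble may appear far away and then invade the system. We obtain the exact exponential rate of the lifetime of the pinned phase. The model for this statement is the theorem of Schonmann and Shlosman \cite{SS} on the planar Ising model. For Ising models in higher dimension, see \cite{BGW} for upper bounds and \cite{CM} for the limit of vanishing temperature. We take from \cite{SS} the general plan: a restricted ensemble for the lower bound, and slowly expanding optimal shapes for the upper bound. Our implementation uses only estimates at the exponential scale, and this is why it covers every dimension and the entire localized phase.

\section{Model and results}

\subsection{The setup}

\subsubsection{The static model}
Fix $d\ge1$. We write $|y|$ for the $\ell^1$ norm on $\R^d$, and \emph{Lipschitz} means $1$-Lipschitz for this norm. We also write $|P|$ for the Lebesgue measure of $P\subset\R^d$, and call $P$ \emph{regular} if it is bounded and $|\partial P|=0$. The scale $N\ge1$ is a real number, and $P_N:=\{x\in\Z^d:x/N\in P\}$.

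A \emph{height function} on a subset of $\Z^d$ is an integer-valued Lipschitz function $\xi$ with $\xi_x\equiv|x|$ modulo $2$. For a Lipschitz $u:\R^d\to\R$, let $[u]_N(x)$ be the smallest integer which is at least $Nu(x/N)$ and has the parity of $|x|$. Then $[u]_N$ is a height function. The lowest nonnegative height function is $\xi^{\min}:=[0]_N$.

Let $0\le a\le b$ be Lipschitz functions on $\R^d$, the \emph{floor} and the \emph{ceiling}. We assume that $D:=\{a<b\}$ is nonempty and regular, and that $|\partial\{a>0\}|=0$. The state space is
\[
\Omega_N=\Omega_N(a,b):=\{\xi\text{ height function on }\Z^d:\ [a]_N\le\xi\le[b]_N\}.
\]
Only the sites of $D_N$ can move. For $\gl>0$ and $\gs\in\R$, let $\mu_N$ be the probability on $\Omega_N$ given by
\begin{equation}\label{mu}
\mu_N(\xi)\propto\gl^{H(\xi)}e^{\frac{\gs}{N}A(\xi)},\qquad H(\xi):=\sum_{x\in D_N}\ind_{\{\xi_x=0\}},\quad A(\xi):=\sum_{x\in D_N}\xi_x .
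\end{equation}
Zero boundary conditions on a regular open set $D$ correspond to $a=0$ and $b=\dist(\cdot,D^c)$. For $D=(0,2)$ and integer $N$, this is the model of \cite{LY}. Other boundary conditions, such as those of \cite{LT}, are obtained by taking for $a$ and $b$ the extremal nonnegative Lipschitz extensions of the boundary data.

\subsubsection{The dynamics}
Set $h=\gs/N$. Each site $x$ carries a Poisson clock of rate one. When it rings, nothing happens unless the $2d$ neighbors of $x$ have a common height $k\ge1$. In that case $\xi_x$ is set to $k+1$ with probability
\begin{equation}\label{rate}
\frac{e^{2h}}{e^{2h}+\gl^{\ind_{\{k=1\}}}},
\end{equation}
and to $k-1$ otherwise. Moves which leave $\Omega_N$ are cancelled. This is the heat-bath dynamics $(\eta_t)_{t\ge0}$ for $\mu_N$. It is reversible, and it is irreducible by Lemma \ref{basic}. Let $\cL_N$ be its generator and $0=\gamma_0^N<\gamma_1^N\le\gamma_2^N\le\dots$ the eigenvalues of $-\cL_N$. The relaxation time is $\Trel^N:=1/\gamma_1^N$.

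With no cancellation, the rule \eqref{rate} defines the \emph{infinite volume dynamics} with field $h$, on the set of all nonnegative height functions on $\Z^d$.

\subsection{Equilibrium results}

For $p\in[-1,1]^d$, let $\cN_n(p,\delta)$ be the number of height functions on $\{1,\dots,n\}^d$ with $|\xi_x-p\cdot x|\le\delta n$ for all $x$. Let $\cP_n(\delta)$ be the sum of $\gl^{\#\{x:\xi_x=0\}}$ over the height functions on this cube with values in $[0,\delta n]$. We set
\begin{equation}\label{defS}
S(p):=\lim_{\delta\downarrow0}\limsup_{n\to\infty}\frac{\log\cN_n(p,\delta)}{n^d},\qquad \Sp(\gl):=\lim_{\delta\downarrow0}\limsup_{n\to\infty}\frac{\log\cP_n(\delta)}{n^d}.
\end{equation}
The \emph{surface tension} and the \emph{pinning free energy} are
\[
s(p):=S(0)-S(p),\qquad F=F(\gl):=\Sp(\gl)-S(0).
\]
We check in Section \ref{sec:eq} that both are nonnegative, that $F=0$ for $\gl\le1$, and that $F>0$ for $\gl>4$. The \emph{localized phase} is the set of $\gl$ for which $F(\gl)>0$.

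Let $X$ be the set of Lipschitz functions $u$ with $a\le u\le b$. It is convex, and compact for the uniform distance $\|\cdot\|$. The free energy of a profile $u\in X$ is
\begin{equation}\label{defJ}
J(u):=W(u)-\gs V(u),\qquad W(u):=\int_{D\cap\{u>0\}}\big(F+s(\nabla u)\big),\qquad V(u):=\int_Du .
\end{equation}
When $a=0$ these integrals do not depend on the ceiling, and we use them for any nonnegative Lipschitz function with compact support.

It is convenient to normalize the weights as follows. For $P\subset D$ and $\cA\subset\Omega_N$, set
\[
w_P(\xi):=\prod_{x\in P_N}e^{-\Sp(\gl)}\gl^{\ind_{\{\xi_x=0\}}}e^{\gs\xi_x/N},\qquad w:=w_D,\qquad \bZ(\cA):=\sum_{\xi\in\cA}w(\xi).
\]
Thus $\mu_N(\cA)=\bZ(\cA)/\bZ(\Omega_N)$. Let $\hat\xi(y):=\xi_{\lfloor Ny\rfloor}/N$ be the rescaled interface, which is within $C/N$ of $X$. The \emph{tube} of width $\delta$ around $u$ is
\[
B_N(u,\delta):=\{\xi\in\Omega_N:\|\hat\xi-u\|<\delta\}.
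\]
A \emph{limit point} of a family $\cA_N\subset\Omega_N$ is a uniform limit of functions $\hat\xi$ with $\xi\in\cA_N$, along some sequence $N\to\infty$. The limit points form a compact subset of $X$.

\begin{proposition}\label{ldp}
The functional $J$ is bounded and lower semicontinuous on $X$. For every $u\in X$, every $\delta>0$ and every family $\cA_N\subset\Omega_N$,
\begin{align}
\liminf_{N\to\infty}N^{-d}\log\bZ(B_N(u,\delta))&\ge-J(u),\label{LB}\\
\limsup_{N\to\infty}N^{-d}\log\bZ(\cA_N)&\le-\inf\{J(z):z\text{ limit point of }(\cA_N)\}.\label{UB}
\end{align}
\end{proposition}

The cheapest bubble of given volume is given by Winterbottom's construction \cite{Win}. Assume $F>0$ and set
\begin{equation}\label{defU}
s^*(y):=\max_{p\in[-1,1]^d}\big(p\cdot y-s(p)\big),\qquad U:=(F-s^*)_+,\qquad U_r:=rU(\cdot/r),\qquad v_*:=\int_{\R^d}U .
\end{equation}

\begin{proposition}\label{iso}
Assume $F>0$. Every nonnegative Lipschitz function $u$ with compact support satisfies
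\[
W(u)\ge(d+1)\,v_*^{1/(d+1)}\,V(u)^{d/(d+1)},
\]
with equality for $u=U_r$, $r>0$.
\end{proposition}

\subsection{Results for the dynamics}

\subsubsection*{The Arrhenius law}
For $u,u'\in X$, define the communication height and the barrier by
\[
\Phi(u,u'):=\inf\Big\{\sup_{\cC}J:\ \cC\subset X\text{ connected},\ u,u'\in\cC\Big\},\qquad \Delta(u,u'):=\Phi(u,u')-J(u)\vee J(u').
\]
The \emph{activation energies} are
\begin{equation}\label{defE}
E_k:=\sup_{u_0,\dots,u_k\in X}\ \min_{i\ne j}\Delta(u_i,u_j)\in[0,\infty),\qquad k\ge1 .
\end{equation}

\begin{theorem}\label{arr}
For all $d\ge1$, $\gl>0$, $\gs\in\R$, every floor and ceiling as above, and every $k\ge1$,
\[
\lim_{N\to\infty}N^{-d}\log\gamma_k^N=-E_k .
\]
In particular $\Trel^N=\exp((E_1+o(1))N^d)$.
\end{theorem}

Since $\log(1/\min\mu_N)=O(N^d)$, the total variation mixing time has the same asymptotics as $\Trel^N$ (see \cite{LPW}).

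\subsubsection*{The phase diagram}
Assume that $a=0$ and $F>0$, and set $\gs_c:=\inf\{W(u)/V(u):u\in X,\ u\ne0\}$.

\begin{theorem}\label{diagram}
Assume that $a=0$ and $F(\gl)>0$. Then $0<\gs_c<\infty$ and the following holds.
\begin{itemize}
\item[(1)] If $\gs<\gs_c$, the flat profile $0$ is the only minimizer of $J$. If $\gs>\gs_c$, every minimizer has volume at least $((d+1)/\gs)^{d+1}v_*$.
\item[(2)] There exists $\gs_{\mathrm{dyn}}\in(0,\gs_c)$ such that $E_1=0$ for $\gs\le\gs_{\mathrm{dyn}}$ and $E_1>0$ for $\gs>\gs_{\mathrm{dyn}}$.
\end{itemize}
\end{theorem}

By Proposition \ref{ldp}, $\hat\xi$ concentrates on the minimizers of $J$. The static transition is therefore discontinuous, and the three phases found in \cite{LY} exist in every dimension and every domain.

\subsubsection*{Metastability}
When one trap is deeper than all the others, the system leaves it at an exponential time.

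\begin{theorem}\label{meta}
Assume that $E_1>E_2$ and that $J$ has a unique minimizer. There exist a compact set $K\subset X$ and $\rho>0$ such that $\cH_N:=\{\xi:\dist(\hat\xi,K)<\rho\}$ satisfies $\mu_N(\cH_N)\to0$ and, for all $t\ge0$,
\[
\lim_{N\to\infty}\bbP_{\mu_N(\cdot|\cH_N)}\big(\eta_{t\Trel^N}\in\cH_N\big)=e^{-t}.
\]
\end{theorem}

\subsubsection*{The lifetime of the pinned phase}
Set
\begin{equation}\label{defGamma}
\Gamma:=d^dv_*=d^d\int_{\R^d}\big(F(\gl)-s^*(y)\big)_+\,\mathrm dy .
\end{equation}

\begin{theorem}\label{life}
Let $d\ge1$ and $F(\gl)>0$. Consider the infinite volume dynamics with field $h>0$, started from $\xi^{\min}$. Let $t=\exp(\tau h^{-d})$ with $\tau>0$ fixed, and let $h\to0$.
\begin{itemize}
\item[(1)] If $\tau<\Gamma/(d+1)$, then $h\,\eta_t(0)\to0$ in probability, and $\liminf\bbP(\eta_t(0)=0)\ge6^{-d}F(\gl)/\log\gl$.
\item[(2)] If $\tau>\Gamma/(d+1)$, then $h\,\eta_t(0)\to\infty$ in probability.
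\end{itemize}
\end{theorem}

As far as we know this is new even for $d=1$. In that case $s^*=\log\cosh$ and $F(\gl)=\log\frac{\gl}{2\sqrt{\gl-1}}$ for $\gl>2$ (see \cite{LY}).

\subsubsection*{A heuristic}
Take $N=1/h$ and $\gs=1$. Proposition \ref{iso} reads
\begin{equation}\label{defg}
J(u)\ge g(V(u)),\qquad g(v):=(d+1)v_*^{1/(d+1)}v^{d/(d+1)}-v,
\end{equation}
and
\begin{equation}\label{defJr}
J_r:=J(U_r)=g(r^{d+1}v_*)=v_*r^d(d+1-r).
\end{equation}
The function $g$ increases strictly up to the critical volume $v_c:=d^{d+1}v_*=d\,\Gamma$, where it equals $\Gamma$, and decreases strictly afterwards. So $U_d$ is the critical bubble, and it should appear at a given place at rate $e^{-\Gamma N^d}$. If supercritical bubbles spread at speed $e^{o(N^d)}$, the origin is reached by time $t$ when $t^{d+1}e^{-\Gamma N^d}$ is large.

\begin{rem}
Our estimates hold up to factors $e^{o(N^d)}$. In particular, when $E_1=0$ we prove subexponential relaxation, and not polynomial relaxation. On this point the one-dimensional results of \cite{LT,LY} are more precise.
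\end{rem}

\subsection{Organization of the paper}
Section \ref{sec:eq} contains the proof of Proposition \ref{ldp}. The two halves of Theorem \ref{arr} are proved in Sections \ref{sec:low} and \ref{sec:up}; the central estimate is Proposition \ref{tube}. Theorems \ref{diagram} and \ref{meta} are proved in Section \ref{sec:meta}, and Theorem \ref{life} in Sections \ref{sec:life1} and \ref{sec:life2}. Proposition \ref{iso} is proved in the Appendix.

\subsection*{Notation}
Constants $c,C>0$ may change from line to line and never depend on $N$. Inequalities are meant for $N$ large, all other parameters being fixed. Cubes in $\R^d$ are closed and parallel to the axes. With $r_N$ denoting the jump rates, we use the unnormalized norm and Dirichlet form
\[
\|f\|_w^2:=\sum_\xi w(\xi)f(\xi)^2,\qquad\cE(f):=\frac12\sum_{\xi,\xi'}w(\xi)r_N(\xi,\xi')\big(f(\xi')-f(\xi)\big)^2 .
\]
Every allowed flip has rate at least $c$, and each one-site factor in $w$ lies in $[e^{-C},e^C]$. For $\cA\subset\Omega_N$, we let $\partial\cA$ be the set of $\xi\in\cA$ from which one flip leads out of $\cA$.

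\section{Asymptotics of partition functions}\label{sec:eq}

We follow the usual scheme for variational principles \cite{CKP,KMT}, with an additional type of cell for the contact set. For the dynamics we also need the upper bound on subsets of $D$.

\subsection{Height functions}
The minimum and the maximum of two height functions are height functions.

\begin{lemma}\label{basic}
\begin{itemize}
\item[(1)] A height function on a finite set extends to $\Z^d$. If it lies between two height functions $\zeta^-\le\zeta^+$ on $\Z^d$, the extension can be chosen between them.
\item[(2)] Any $\xi,\xi'\in\Omega_N$ are joined by a path of $\frac12\sum_x|\xi_x-\xi'_x|$ flips which stays between $\xi\wedge\xi'$ and $\xi\vee\xi'$.
\item[(3)] At most $2^{\#G}$ height functions on $\Z^d$ have prescribed values outside a finite set $G$. If $P$ is regular, the elements of $\Omega_N$ have at most $e^{(|P|+o(1))N^d}$ distinct restrictions to $P_N$.
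\end{itemize}
\end{lemma}

\begin{proof}
(1) Use $x\mapsto\min_y(\xi_y+|x-y|)$, and truncate it by $\zeta^-$ and $\zeta^+$.

(2) Among the sites where $\xi>\xi'$, if any, choose $x$ with $\xi_x$ maximal. A neighbor $y$ with $\xi_y=\xi_x+1$ would satisfy $\xi_y\ge\xi'_x+3>\xi'_y$, contradicting maximality. Hence $x$ is a local maximum and can be flipped down. Iterate, and treat the sites where $\xi<\xi'$ symmetrically.

(3) The height at a site has two possible values once the height at a neighbor is known. This gives the first claim. It also bounds by $CN2^n$ the number of restrictions to a box with $n$ sites. Now cover $P$ by finitely many cubes of total volume close to $|P|$.
\end{proof}

\begin{lemma}\label{entropy}
\begin{itemize}
\item[(1)] The function $S$ is even and upper semicontinuous, $0\le S\le\log2$, and $S(p)=0$ if $|p|_\infty=1$.
\item[(2)] For $|p|_\infty<1$ and $\delta>0$, we have $\liminf_n n^{-d}\log\cN_n(p,\delta)\ge S(p)$ and $\liminf_n n^{-d}\log\cP_n(\delta)\ge\Sp(\gl)$.
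\item[(3)] We have $F\ge0$, with equality for $\gl\le1$ and strict inequality for $\gl>4$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Upper semicontinuity follows from $\cN_n(p',\delta)\le\cN_n(p,\delta+|p-p'|)$. Evenness and the bounds are clear. If $|p_i|=1$, then on each line in direction $i$ at most $\delta n$ steps go against the slope. The resulting entropy per site vanishes with $\delta$.

(2) Fix $\theta\in(0,1)$ and set $\kappa=\theta(1-|p|_\infty)/4$. There are arbitrarily large $m$ with $\cN_m(p,\kappa)\ge e^{(S(p)-\theta)m^d}$. Let $\ell$ be the smallest even integer above $(1+\theta)m$. Consider the cubes $z+\{1,\dots,m\}^d$, $z\in\ell\Z^d$, contained in $\{1,\dots,n\}^d$. On each of them place a translate of any function counted by $\cN_m(p,\kappa)$, raised by an even integer within $1$ of $p\cdot z$. If $x,y$ belong to different cubes then $|x-y|\ge\theta m$, so that
\[
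|\xi_x-\xi_y|\le|p|_\infty|x-y|+2\kappa m+2\le|x-y| .
\]
We thus get a height function. Any extension of it is within $Cm$ of $p\cdot x$ on $\{1,\dots,n\}^d$. The $\liminf$ is therefore at least $(m/\ell)^d(S(p)-\theta)$. Let $m\to\infty$ and then $\theta\to0$. For $\cP_n$ use the same construction with $p=0$, no raising, and a nonnegative extension. Each site between the cubes has weight at least $\gl\wedge1$.

(3) Raising the functions counted by $\cN_n(0,\delta)$ until they are positive gives $\cP_n(3\delta)\ge\cN_n(0,\delta)$. If $\gl\le1$ then $\cP_n(\delta)\le\cN_n(0,\delta)$. Finally, $\xi^{\min}$ alone shows that $\Sp(\gl)\ge\frac12\log\gl$.
\end{proof}

\subsection{Proof of Proposition \ref{ldp}}
Fix $u\in X$. Let $j:=(F+s(\nabla u))\ind_{\{u>0\}}-\gs u$, which is bounded on $D$, and let $J(u;P):=\int_Pj$. Let $\bZ^P(u,\delta)$ be the sum of $w_P$ over the distinct restrictions to $P_N$ of the elements of $B_N(u,\delta)$.

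\begin{lemma}\label{local}
For every regular $P\subset D$,
\[
\lim_{\delta\downarrow0}\limsup_{N\to\infty}N^{-d}\log\bZ^P(u,\delta)\le-J(u;P).
\]
\end{lemma}

Lemma \ref{local} with $P=D$ implies \eqref{UB}. Indeed, cover the set of limit points by finitely many small balls centered in it; by compactness of $X$, the corresponding tubes cover $\cA_N$ for large $N$. If $u_k\to u$, then $B_N(u_k,\delta/2)\subset B_N(u,\delta)$ for large $k$, so Lemma \ref{local} and \eqref{LB} give lower semicontinuity. It remains to prove these two estimates, and we use the same covering for both.

For almost every $y\in D$, the function $u$ is differentiable at $y$, $y$ is a Lebesgue point of $j$, and $y\notin\partial\{a>0\}$. For such $y$ let $p=\nabla u(y)$ and let $L$ be the affine function tangent to $u$ at $y$. If $u(y)=0$, then $L=0$ and $a$ vanishes near $y$. Let $\gep\in(0,1)$ and $\kappa=\kappa(y)\in(0,1)$. Every small enough cube $Q$ centered at $y$, of side $r$, satisfies
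\begin{equation}\label{cube}
r\le\gep,\qquad|u-L|\le\kappa r\text{ on }Q,\qquad\big|J(u;Q)-j(y)|Q|\big|\le\gep|Q|,
\end{equation}
and also $u>5\kappa r$ on $Q$ if $u(y)>0$. By Vitali's theorem, finitely many disjoint such cubes inside $P$ cover all of $P$ but a regular set of measure at most $\gep$. We may impose on them any further smallness condition depending on $y$. Up to $O(N^{d-1})$ sites, $Q_N$ is an even translate of $\{1,\dots,n\}^d$ with $n\sim rN$.

\begin{proof}[Proof of Lemma \ref{local}]
Choose $\kappa(y)$ so that the relevant $\limsup$ in \eqref{defS}, with $4\kappa$ in place of $\delta$, is within $\gep$ of its limit. Take $\delta$ smaller than $\kappa r$ for all the selected cubes. On $Q_N$, an element of $B_N(u,\delta)$ is within $3\kappa rN$ of $NL(\cdot/N)$, and it has no contact if $u(y)>0$. The total weight of its possible restrictions is thus at most $\exp(N^d|Q|(-j(y)+C\gep))$. By Lemma \ref{basic}(3), the uncovered part of $P$ contributes a factor at most $e^{C\gep N^d}$. We multiply these bounds and use \eqref{cube}.
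\end{proof}

\begin{proof}[Proof of \eqref{LB}]
Take $P=D$. We use $[u]_N$ outside the cubes. We also use it in the cubes with $|p|_\infty=1$, for which $S(p)=0$ and $\kappa$ is arbitrary.

For the other cubes take $\kappa=\gep(1-|p|_\infty)/10$, and let $Q'$ be the concentric cube of side $(1-\gep)r$. On $Q'_N$ we allow all the height functions such that
\[
\begin{cases}
0\le\xi_x/N\le\kappa r&\text{if }u(y)=0,\\
\kappa r\le\xi_x/N-L(x/N)\le3\kappa r&\text{if }0<u(y)<b(y),\\
\kappa r\le L(x/N)-\xi_x/N\le3\kappa r&\text{if }u(y)=b(y).
\end{cases}
\]
Recall that $a(y)<b(y)$. If $r$ is small, these functions lie between $\zeta^-:=[a\vee(u-\delta/2)]_N$ and $\zeta^+:=[b\wedge(u+\delta/2)]_N$. If $x\in Q'_N$ and $x'$ is on the outermost layer of $Q_N$, then $|x-x'|\ge\gep rN/2-1$, and so
\[
|\xi_x-[u]_N(x')|\le|p|_\infty|x-x'|+4\kappa rN+2\le|x-x'| .
\]
By Lemma \ref{basic}(1), $\xi$ extends to $Q_N$, between $\zeta^-$ and $\zeta^+$, with the values $[u]_N$ on that layer.

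These choices can be made independently in all the cubes, and they produce elements of $B_N(u,\delta)$. By Lemma \ref{entropy}(2), each $Q'$ contributes a factor at least $\exp(N^d|Q'|(-j(y)-C\gep))$. The sites not accounted for are at most $C\gep N^d$ in number. Hence $\bZ(B_N(u,\delta))\ge\exp(-N^d(J(u)+C\gep))$.
\end{proof}

We can now check that $s\ge0$. Take $a=0$, $b(y)=(3-|y|)_+$, $u=b\wedge1$ and $u_k(y)=b(y)\wedge(1+\dist(p\cdot y,\Z/k))$. Then $u_k\to u$ and $W(u_k)\to W(u)+s(p)|\{|y|<2\}|$. Lower semicontinuity gives $s(p)\ge0$.

\section{Bottlenecks and lower bound on the relaxation time}\label{sec:low}

A barrier for $J$ produces a bottleneck for the chain.

\begin{proposition}\label{bottle}
Let $E>0$ and let $u_0,\dots,u_k\in X$ satisfy $\Delta(u_i,u_j)>E$ for $i\ne j$. There exist $\rho>0$ and compact sets $K_i\subset X$ containing $u_i$, at mutual distances larger than $2\rho$, such that the sets $\cA_i:=\{\xi\in\Omega_N:\dist(\hat\xi,K_i)<\rho\}$ satisfy
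\[
\cE(\ind_{\cA_i})\le e^{-EN^d}\,\bZ(\cA_i).
\]
\end{proposition}

\begin{proof}
Let $\cC_i$ be the connected component of $u_i$ in the compact set $Y_i:=\{J\le J(u_i)+E\}$. The $\cC_i$ are disjoint, since otherwise some $\Delta(u_i,u_j)$ would be at most $E$. In a compact metric space, every neighborhood of a connected component contains an open and closed set which contains that component. We can thus find disjoint sets $K_i\supset\cC_i$, with $K_i$ open and closed in $Y_i$.

Take $\rho$ smaller than half the distances between the $K_i$, and smaller than each $\dist(K_i,Y_i\setminus K_i)$. A limit point of $\partial\cA_i$ is at distance exactly $\rho$ from $K_i$, so it is not in $Y_i$. Hence the minimum of $J$ over these limit points is strictly larger than $J(u_i)+E$. Since $\cE(\ind_{\cA_i})\le\#D_N\,\bZ(\partial\cA_i)$ and $\cA_i\supset B_N(u_i,\rho)$, we conclude with Proposition \ref{ldp}.
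\end{proof}

Let $0<E<E_k$. The sets $\cA_0,\dots,\cA_k$ are disjoint, so $\cE(f)\le(k+1)e^{-EN^d}\|f\|_w^2$ on the span of their indicators. The min-max principle gives $\gamma_k^N\le(k+1)e^{-EN^d}$. If $E_k=0$ we simply use $\gamma^N_k\le\#D_N$. In both cases
\begin{equation}\label{half}
\limsup_{N\to\infty}N^{-d}\log\gamma_k^N\le-E_k .
\end{equation}

\section{Upper bound on the relaxation time}\label{sec:up}

\subsection{Reduction to thin tubes}

\begin{proposition}\label{tube}
Let $u\in X$ and $\gep>0$. For every sufficiently small $\delta>0$, all large $N$ and all $f:\Omega_N\to\R$,
\begin{equation}\label{poinc}
\min_{m\in\R}\sum_{\xi\in B_N(u,\delta)}w(\xi)\big(f(\xi)-m\big)^2\le e^{\gep N^d}\cE(f).
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{arr} from Proposition \ref{tube}]
Fix $E>E_k$ and $0<\gep<E-E_k$. We first select the bottoms of the deep wells. Given $u_1,\dots,u_i$, with $i\ge0$, let
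\[
X_i:=\{z\in X:\ \Phi(z,u_j)\ge J(z)+E\text{ for all }j\le i\}.
\]
If $X_i\ne\emptyset$, choose $u_{i+1}\in X_i$ with $J(u_{i+1})\le\inf_{X_i}J+\gep$. For $j<i$ we have $J(u_j)\le J(u_i)+\gep$, and so $\Delta(u_i,u_j)\ge E-\gep>E_k$. By \eqref{defE}, the procedure stops with $n\le k$ points. Therefore
\begin{equation}\label{bottoms}
\text{for every $z\in X$ there is $i\le n$ such that }\Phi(z,u_i)<J(z)+E .
\end{equation}

For each $u\in X$ choose $\delta_u$ such that $B_u:=B_N(u,\delta_u)$ satisfies \eqref{poinc} and, using Lemma \ref{local}, $\bZ(B_u)\le e^{-N^d(J(u)-\gep)}$. Let $m_u$ be the $w$-average of $f$ on $B_u$.

Suppose that $z\in X$ satisfies $\|z-u\|<\delta_u$ and $\|z-u'\|<\delta_{u'}$. Then $B_u\cap B_{u'}$ contains a tube around $z$, so it has weight at least $e^{-N^d(J(z)+\gep)}$. Summing $(m_u-m_{u'})^2\le2(f-m_u)^2+2(f-m_{u'})^2$ over this set against $w$, we get
\[
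(m_u-m_{u'})^2\le4e^{N^d(J(z)+2\gep)}\cE(f).
\]
Now let $u,u'$ be arbitrary, and let $\cC$ be a connected set containing them on which $J\le\Phi(u,u')+\gep$. By connectedness, $u$ and $u'$ are linked by a finite chain of our balls in which consecutive balls meet inside $\cC$. The chain does not depend on $N$ or $f$. Hence, for $N$ large depending on $u$ and $u'$,
\begin{equation}\label{chain}
(m_u-m_{u'})^2\le e^{N^d(\Phi(u,u')+4\gep)}\cE(f).
\end{equation}

Cover $X$ by finitely many balls with centers $z$ and radii $\delta_z/2$. The corresponding tubes $B_z$ cover $\Omega_N$. If $m_{u_1}=\dots=m_{u_n}=0$, then \eqref{bottoms} and \eqref{chain} give
\[
\|f\|_w^2\le\sum_z\Big(2e^{\gep N^d}\cE(f)+2\bZ(B_z)m_z^2\Big)\le e^{N^d(E+6\gep)}\cE(f).
\]
This holds on a subspace of codimension at most $k$, so $\gamma_k^N\ge e^{-N^d(E+6\gep)}$. Together with \eqref{half}, this proves the theorem.
\end{proof}

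\subsection{Proof of Proposition \ref{tube}}

We join any $\varphi,\psi\in B:=B_N(u,\delta)$ by a path along which $\psi$ gradually replaces $\varphi$, behind a front of small volume. A flat front does not work: where $u$ has maximal slope, there may be no room to connect the two functions. We use fronts which follow the level sets of $u$, tilted so that they have no volume. Constants $C$ below do not depend on $\gep$.

\subsubsection*{Step 1: The fronts}
Choose $\alpha\in(0,1)$ with $|\{\partial_1u=-\alpha\}|=0$; this excludes only countably many values. Set $\vartheta(y):=u(y)+\alpha y_1$. The gradient of $\vartheta$ vanishes almost everywhere on each of its level sets, so all the level sets are negligible. Hence there is $\rho>0$ such that $|D\cap\{t<\vartheta<t+2\rho\}|\le\gep$ for all $t$. For $k\in\Z$, split $D$ into the three regular sets
\[
P^k:=D\cap\{\vartheta\ge k\rho\},\qquad M^k:=D\cap\{\vartheta\le(k-2)\rho\},\qquad G^k:=D\setminus(P^k\cup M^k).
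\]
We have $|G^k|\le\gep$. Fix $k_0$ with $M^{k_0}=P^{-k_0}=D$. By Lemma \ref{local}, for all small enough $\delta\le\rho/2$ and all $|k|\le k_0$,
\begin{equation}\label{twosides}
\bZ^{P^k}(u,\delta)\,\bZ^{M^k}(u,\delta)\le\exp\big(N^d(-J(u)+C\gep)\big).
\end{equation}

\subsubsection*{Step 2: The paths}
A \emph{cluster} is a connected component of $\{x:\varphi_x\ne\psi_x\}$. It is \emph{small} if it has at most $\sqrt N$ sites, and \emph{large} otherwise. The difference $\varphi-\psi$ is even and varies by at most $2$ along an edge, so its sign is constant on each cluster. Replacing $\varphi$ by $\psi$ on a union of clusters gives an element of $B$.

Starting from $\varphi^0=\varphi$, make this replacement first on the small clusters, then on the large clusters where $\varphi>\psi$, and then on the remaining ones. Call the results $\varphi^1$, $\varphi^2$ and $\varphi^3=\psi$. Both $\varphi^i$ and $\varphi+\psi-\varphi^i$ belong to $B$. We consider three \emph{stages}, given by the pairs
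\[
(\xi,\xi')=(\varphi^0,\varphi^1),\qquad(\varphi^1,\varphi^2),\qquad(\varphi^3,\varphi^2).
\]
For each stage and each $|k|\le k_0$, we construct $\zeta^k\in B$ such that
\begin{equation}\label{interp}
\zeta^k=\xi'\text{ on }P^k_N,\qquad\zeta^k=\xi\text{ on }M^{k+1}_N .
\end{equation}

In the first stage, replace $\varphi$ by $\psi$ on the small clusters which meet $P_N^k$. These clusters do not meet $M^{k+1}_N$, which is at distance at least $\rho N/2$ from $P^k_N$.

In the other two stages we have $\xi'\le\xi$, and we set
\[
\zeta^k_x:=\xi_x\wedge\min_{x'\in P^k_N}\big(\xi'_{x'}+|x-x'|\big).
\]
This height function lies between $\xi'$ and $\xi$, and it equals $\xi'$ on $P^k_N$. If $x\in M_N^{k+1}$ and $x'\in P^k_N$, then
\[
\xi_x-\xi'_{x'}\le N\big(u(x/N)-u(x'/N)\big)+2\delta N\le-\rho N+\alpha|x-x'|+2\delta N\le|x-x'| .
\]
Thus $\zeta^k_x=\xi_x$, and \eqref{interp} holds.

Note that $\zeta^{k_0}=\xi$ and $\zeta^{-k_0}=\xi'$. Join $\zeta^k$ to $\zeta^{k-1}$ as in Lemma \ref{basic}(2). Every configuration $\zeta$ on this piece of path satisfies
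\begin{equation}\label{piece}
\zeta=\xi'\text{ on }P^k_N,\qquad\zeta=\xi\text{ on }M^k_N .
\end{equation}
Concatenate the pieces, running the third stage backwards, and erase the loops. We obtain a path from $\varphi$ to $\psi$ of length at most $C(\gep)N^{d+1}$.

\subsubsection*{Step 3: The congestion}
Fix a stage, an index $k$ and a configuration $\zeta$, and drop $k$ from the notation. To a pair $(\varphi,\psi)$ for which \eqref{piece} holds we associate
\begin{itemize}
\item[(i)] the restrictions of $\bar\zeta:=\varphi+\psi-\zeta$ to $P_N$ and to $M_N$;
\item[(ii)] the restrictions of $\varphi$ and $\psi$ to $G_N$;
\item[(iii)] the list of the signs of $\varphi-\psi$ on the large clusters, in lexicographic order.
\end{itemize}
These data determine the pair. Indeed $\{\zeta_x,\bar\zeta_x\}=\{\varphi_x,\psi_x\}$ on $P_N\cup M_N$, so (i) and (ii) determine $\varphi\wedge\psi$, $\varphi\vee\psi$ and the clusters. The large clusters are resolved by (iii). At a site $x\in P_N\cup M_N$ in a small cluster, we have $\zeta_x=\varphi_x$ if the stage is the first and $x\in M_N$, and $\zeta_x=\psi_x$ otherwise.

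By \eqref{piece}, each of the two functions in (i) is the restriction of an element of $B$. There are at most $e^{C\gep N^d}$ possibilities for (ii), by Lemma \ref{basic}(3). There are $e^{o(N^d)}$ possibilities for (iii), since there are at most $\#D_N/\sqrt N$ large clusters. As $w$ is a product over sites,
\[
w(\varphi)w(\psi)\le e^{C\gep N^d}\,w(\zeta)\,w_P(\bar\zeta)\,w_M(\bar\zeta).
\]
We sum over the data using \eqref{twosides}, and then over the stages and $k$. This gives
\[
\sum_{(\varphi,\psi)\text{ whose path visits }\zeta}w(\varphi)w(\psi)\le w(\zeta)\exp\big(N^d(-J(u)+C\gep)\big).
\]

\subsubsection*{Step 4: Conclusion}
By the Cauchy--Schwarz inequality along the paths and the lower bound on the rates,
\[
\sum_{\varphi,\psi\in B}w(\varphi)w(\psi)\big(f(\varphi)-f(\psi)\big)^2\le\exp\big(N^d(-J(u)+C\gep)\big)\,\cE(f).
\]
The left-hand side is $2\bZ(B)$ times the left-hand side of \eqref{poinc}. Since $\bZ(B)\ge e^{-N^d(J(u)+\gep)}$ by \eqref{LB}, we obtain \eqref{poinc} with $C\gep$ in place of $\gep$. This suffices, as $\gep$ is arbitrary. \qed

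\section{Phase diagram and metastability}\label{sec:meta}

\begin{proof}[Proof of Theorem \ref{diagram}]
We display the dependence on $\gs$. By Proposition \ref{iso}, $W/V\ge(d+1)(v_*/V)^{1/(d+1)}$. Hence $\gs_c\in(0,\infty)$, and minimizing sequences for $W/V$ have volume bounded away from zero. By lower semicontinuity the infimum is attained, at some $u_c\ne0$. Part (1) follows from the definition of $\gs_c$ and the same inequality.

For (2), note that $E_1$ is continuous in $\gs$, because $|J_\gs-J_{\gs'}|\le|\gs-\gs'|V(b)$. It is therefore enough to prove the three following claims.

\emph{If $\gs\ge\gs_c$ then $E_1(\gs)>0$.} A connected set containing $0$ and $u_c$ contains profiles of every volume in $[0,V(u_c)]$. Applying Proposition \ref{iso} at a fixed small volume gives $\Phi_\gs(0,u_c)>0$. On the other hand $J_\gs(0)\vee J_\gs(u_c)=0$.

\emph{If $0\le\gs\le F/\diam D$ then $E_1(\gs)=0$.} Let $u\in X$ and $0\le t<t'$. The function $\chi:=(u-t)_+-(u-t')_+$ vanishes outside $D$, so
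\[
V(\chi)\le\diam D\int|\partial_1\chi|\le\diam D\;|\{t<u\le t'\}| .
\]
Since $s\ge0$, we also have $W((u-t)_+)-W((u-t')_+)\ge F|\{t<u\le t'\}|$. Hence $J_\gs$ does not increase along the path $t\mapsto(u-t)_+$. So $\Phi_\gs(u,0)=J_\gs(u)$ for all $u$, which implies $E_1(\gs)=0$.

\emph{If $E_1(\gs')=0$ and $\gs<\gs'$ then $E_1(\gs)=0$.} By the first claim $\gs'<\gs_c$. Thus $J_{\gs'}\ge0$, and $\Phi_{\gs'}(z,0)=J_{\gs'}(z)$ for all $z$. Given $u\in X$, let $\bar u$ minimize $J_{\gs'}$ over $\{z\in X:z\ge u\}$. Let $\cC$ be a connected set containing $\bar u$ and $0$, on which $J_{\gs'}\le J_{\gs'}(\bar u)+\gep$. From \eqref{defJ} we have $J(z\wedge u)+J(z\vee u)=J(z)+J(u)$. For $z\in\cC$, the minimality of $\bar u$ then gives $J_{\gs'}(z\wedge u)\le J_{\gs'}(u)+\gep$. Since $V(z\wedge u)\le V(u)$, it follows that $J_\gs(z\wedge u)\le J_\gs(u)+\gep$. The set $\{z\wedge u:z\in\cC\}$ is connected and contains $u$ and $0$. Letting $\gep\to0$, we get $\Phi_\gs(u,0)=J_\gs(u)$.
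\end{proof}

\begin{proof}[Proof of Theorem \ref{meta}]
Take $E\in(E_2,E_1)$ and apply Proposition \ref{bottle} with $k=1$. One of $K_0,K_1$ is at distance larger than $\rho$ from the minimizer of $J$; call it $K$. Then $\mu_N(\cH_N)\to0$ by Proposition \ref{ldp}.

Let $(c_i)_{i\ge0}$ be the coordinates of $f:=\ind_{\cH_N}/\|\ind_{\cH_N}\|_w$ in an orthonormal basis of eigenfunctions. We have $c_0^2=\mu_N(\cH_N)\to0$. By Theorem \ref{arr} with $k=2$, we also have $\sum_{i\ge2}c_i^2\le\cE(f)/\gamma_2^N\to0$. Hence $c_1^2\to1$. The probability in the statement equals $\sum_ic_i^2\exp(-t\gamma_i^N/\gamma_1^N)$, which converges to $e^{-t}$.
\end{proof}

\section{Lower bound on the lifetime of the pinned phase}\label{sec:life1}

From now on $N=1/h$, $\gs=1$, $a=0$ and $F>0$; in particular $\gl>1$. We couple all the dynamics by using the same clocks and the same uniform variables for the choice \eqref{rate}. This coupling is monotone in the initial condition and in the ceiling, the infinite volume dynamics having ceiling $+\infty$. Indeed the update rule preserves the order, and a ceiling $b$ replaces the updated value at $x$ by its minimum with $[b]_N(x)$.

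\subsection{The restricted ensemble}
Let $t=e^{\tau N^d}$ and $\ell=\lceil N^2t\rceil$. We work on the torus $(\Z/2\ell\Z)^d$. Given a large integer $L$, set $\gep_L:=L^{-d-1}$. Let $\cR$ be the set of nonnegative height functions on the torus such that
\begin{equation}\label{defR}
\sum_{x\in Q_N}(\xi_x-\gep_LN)_+\le(v_c-1/L)N^{d+1}\quad\text{for every cube $Q$ of side $L$.}
\end{equation}
If $\xi\in\cR$, then $\sum_{x\in Q_N}\xi_x\le(v_c+o(1))N^{d+1}$ for all such cubes. By the Lipschitz property it follows that $\xi\le KN$, for a constant $K$. In this section, $K$ and $C$ do not depend on $L$.

Let $\nu$ be the probability on $\cR$ with the weights \eqref{mu}, the sums running over the torus. It is invariant under even translations.

\begin{proposition}\label{restricted}
For $L$ large and every $v\in(0,v_c]$,
\begin{equation}\label{r1}
\limsup_{N\to\infty}N^{-d}\log\nu\Big(\sum_{|x|_\infty\le LN+1}\xi_x\ge vN^{d+1}\Big)\le-\frac vd+\frac CL,
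\end{equation}
and
\begin{equation}\label{r2}
\lim_{N\to\infty}\nu\Big(\#\{x:|x|_\infty\le3LN,\ \xi_x=0\}\le\frac{F}{\log\gl}(LN)^d\Big)=0 .
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{life}(1) from Proposition \ref{restricted}]
Consider the dynamics on $\Z^d$ and on the torus, both started from $\xi^{\min}$. They can differ at the origin at time $t$ only if the clocks have rung in order along a path of $\ell-1$ sites ending there. This has probability at most $(2dt)^{\ell-1}/(\ell-1)!$, which tends to zero.

The torus dynamics started from $\xi^{\min}$ lies below the one started from $\nu$. Let $\tilde\eta$ be the chain started from $\nu$ in which the moves leaving $\cR$ are cancelled. It is stationary, and it coincides with the torus dynamics started from $\nu$ until the first cancellation.

A move at $x$ can be cancelled only if $\sum_{|y-x|_\infty\le LN}\xi_y\ge(v_c-2/L)N^{d+1}$. We apply \eqref{r1} around an even site within distance $1$ of $x$, and recall that $v_c=d\,\Gamma$. The expected number of cancellations before time $t$ is at most
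\[
t\,(2\ell)^d\exp\big(-N^d(\Gamma-C/L)\big).
\]
This tends to zero if $(d+1)\tau<\Gamma$ and $L$ is large. Hence $\eta_t(0)\le\tilde\eta_t(0)$ with probability tending to one, and $\tilde\eta_t$ has law $\nu$.

If $\xi_0\ge\delta N$ with $\delta$ small, the sum in \eqref{r1} is at least $c\delta^{d+1}N^{d+1}$. Thus $\nu(\xi_0\ge\delta N)\to0$ when $L$ is large depending on $\delta$, and $h\eta_t(0)\to0$ in probability. Finally, \eqref{r2} and translation invariance give $\liminf\nu(\xi_0=0)\ge6^{-d}F/\log\gl$.
\end{proof}

\subsection{Proof of Proposition \ref{restricted}}
We first show that a profile which is locally subcritical has a cost proportional to its total volume.

\begin{lemma}\label{coercive}
Let $u$ be Lipschitz with compact support. Assume that $0\le u\le K$, and that $\int_Qu\le v_c$ for every cube $Q$ of side $L$. Then $J(u)\ge(1/d-C/L)V(u)$.
\end{lemma}

\begin{proof}
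For $z\in[0,L]^d$ let $\chi_z(y):=\min_i\dist(y_i-z_i,L\Z)$. The average of $|\{u>\chi_z\}|$ over $z$ is at most $2dV(u)/L$; fix $z$ for which this bound holds. The function $u':=u\wedge\chi_z$ is a sum of Lipschitz functions supported in distinct cells of a grid, each of volume at most $v_c$. By Proposition \ref{iso}, each of them satisfies $W\ge(1+1/d)V$, and hence so does $u'$. To conclude, note that $W(u')\le W(u)+(\log2)|\{u>\chi_z\}|$ and $V(u')\ge V(u)-K|\{u>\chi_z\}|$.
\end{proof}

We now press the interface against the wall along the boundary of a well chosen cube, to decouple the inside from the rest of the torus. Let $\rho$ range over the $L^{d+1}$ values in $[2L,3L)\cap L^{-d}\Z$. For $\xi\in\cR$ set
\[
\chi_\rho(y):=\dist\big(|y|_\infty,[\rho,\rho+1/N]\big),\qquad G_\rho:=\{x:\xi_x\ge[\chi_\rho]_N(x)\}.
\]
If $x\in G_\rho$ then $\big||x|_\infty-\rho N\big|\le\xi_x+1$. This forces $|x|_\infty\le4LN$, and for a given $x$ it holds for at most $1+2L^d(\xi_x+1)/N$ values of $\rho$. The sum of $\xi$ over $\{|x|_\infty\le4LN\}$ is at most $CN^{d+1}$. Therefore $\sum_\rho\#G_\rho\le CL^dN^d$, and we can select $\rho=\rho(\xi)$ with
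\begin{equation}\label{smallcut}
\#G_\rho\le CN^d/L .
\end{equation}

Set $\xi':=\xi\wedge[\chi_\rho]_N$. Since $\gl>1$, the weight of $\xi$ is at most $e^{K\#G_\rho}$ times that of $\xi'$. Given $\rho$, the set $G_\rho=\{\xi'=[\chi_\rho]_N\}$ is determined by $\xi'$, so at most $2^{\#G_\rho}$ configurations $\xi$ have the same image.

The function $\xi'$ equals $\xi^{\min}$ on the layer $\{|x|_\infty=\lceil\rho N\rceil\}$. It thus splits into an outer part and an inner part $\xi^{\mathrm{in}}\in\Omega_N(0,b_\rho)$, where $b_\rho(y):=(\rho-|y|_\infty)_+$. If we replace the inner part by any element of the tube $B_N(0,\gep_L)$ of this space, the result is still in $\cR$. This is the reason for the truncation in \eqref{defR}.

For $\cA\subset\cR$, let $\cA^\rho:=\{\xi^{\mathrm{in}}:\xi\in\cA,\ \rho(\xi)=\rho\}$, and let $\bZ_\rho$ denote the weights in $\Omega_N(0,b_\rho)$. For each $\rho$, the total weight of the possible outer parts appears both in the upper bound for the weight of $\cA$ and in the lower bound for that of $\cR$. Using \eqref{smallcut}, and then \eqref{LB} with $J(0)=0$, we get
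\begin{equation}\label{surgery}
\nu(\cA)\le e^{CN^d/L}\sum_\rho\frac{\bZ_\rho(\cA^\rho)}{\bZ_\rho(B_N(0,\gep_L))}\le e^{(C/L+o(1))N^d}\max_\rho\bZ_\rho(\cA^\rho).
\end{equation}

Let $\cA$ be the event in \eqref{r1}. We have $\xi'=\xi$ on $\{|x|_\infty\le LN+1\}$. Hence every limit point $u$ of $\cA^\rho$ has $V(u)\ge v$, and it satisfies the assumptions of Lemma \ref{coercive}. Now \eqref{r1} follows from \eqref{UB} and \eqref{surgery}.

Let $\cA$ be the event in \eqref{r2}. On $\cA^\rho$ we have $\gl^He^{A/N}\le\exp(N^d(FL^d+C))$. Proposition \ref{ldp} with $\gl=1$ and $\gs=0$ gives $\log\#\Omega_N(0,b_\rho)\le(S(0)(2\rho)^d+o(1))N^d$. Since $2\rho\ge4L$, we obtain
\[
\bZ_\rho(\cA^\rho)\le\exp\big(N^d(C+FL^d-F(4L)^d)\big).
\]
For $L$ large, \eqref{surgery} yields \eqref{r2}. \qed

\section{Upper bound on the lifetime: nucleation and growth}\label{sec:life2}

\subsection{The two estimates}
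The function $s^*$ is convex, Lipschitz and nonnegative, with $s^*(0)=0$ and $s^*(y)\ge|y|-\log2$. Hence $U_r$ is an admissible ceiling. Since $r\mapsto rs^*(y/r)$ is nonincreasing, $U_r$ increases with $r$, and
\[
U_r\ge U_{r'}+(r-r')F\quad\text{on }\{U_{r'}>0\},\qquad\text{for }r'<r .
\]
In particular, for $r'<r$,
\begin{equation}\label{contain}
\text{the event $\{\xi\ge[U_{r'}]_N\}$ contains a tube of fixed width around $U_r$.}
\end{equation}
Recall the definition \eqref{defJr} of $J_r$.

\begin{proposition}[Growth]\label{growth}
Let $d<r<R$ and $0<\theta\le(\Gamma-J_r)/2$. There exists $c>0$ such that the chain with ceiling $U_{2R}$, started from $[U_r]_N$, is above $[U_R]_N$ at time $e^{\theta N^d}$ with probability at least $1-e^{-cN^d}$.
\end{proposition}

\begin{proposition}[Nucleation]\label{nucl}
Let $R>d+1$ and $\theta>0$. The chain with ceiling $U_{2R}$, started from $\xi^{\min}$, is above $[U_R]_N$ at time $e^{\theta N^d}$ with probability at least $e^{-\Gamma N^d}$.
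\end{proposition}

\begin{proof}[Proof of Theorem \ref{life}(2) from Propositions \ref{growth} and \ref{nucl}]
Fix $\tau'\in(\Gamma/(d+1),\tau)$, a positive $\theta<\min(\tau-\tau',\Gamma/2)$, and $R>d+1$. Set $T=e^{\theta N^d}$ and $n=\lceil e^{\tau'N^d}\rceil$. Choose $R'>R$ such that $U_{R'}\ge U_R(\cdot-y)$ whenever $|y|_\infty\le3$.

To $z\in\Z^d$ we associate the even site $2\lceil N\rceil z$. We say that $z$ is \emph{active} at step $k$ if $\eta_{kT}$ is above the translate of $[U_R]_N$ centered at that site. Using the clocks of the interval $(kT,(k+1)T]$, run around that site the chain of Proposition \ref{nucl}, and the chain of Proposition \ref{growth} for the radii $R<R'$. Call $(z,k)$ a \emph{seed} if the first chain reaches its target, and a \emph{fault} if the second one does not. By monotonicity:
\begin{itemize}
\item if $(z,k)$ is a seed, then $z$ is active at step $k+1$;
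\item if $z$ is active at step $k$ and $(z,k)$ is not a fault, then every $z'$ with $|z'-z|_\infty\le1$ is active at step $k+1$.
\end{itemize}
Seeds and faults at $(z,k)$ and $(z',k')$ depend on disjoint sets of clocks if $k\ne k'$ or $|z-z'|\ge C$.

\emph{Faults are sparse.} Any $m$ given pairs are all faults with probability at most $e^{-c'mN^d}$, where $c'>0$ does not depend on $m$. Fix $m\ge2$ with $c'm>(d+2)\tau'$, and set $\ell=m(2m+1)$. By a union bound, with probability tending to one, each of the boxes
\begin{equation}\label{boxes}
\big(z+[-m-1,m+1]^d\big)\times[k,k+\ell),\qquad|z|_\infty\le n,\quad k\le n^2,
\end{equation}
contains fewer than $m$ faults. We assume that this is the case.

\emph{Activity spreads.} Call $z$ \emph{good} at step $k$ if $z+[-m,m]^d$ contains at least $m$ active sites. We claim that, for $z$ and $k$ as in \eqref{boxes}, every $z'$ with $|z'-z|_\infty\le1$ is then good at step $k+\ell$. Indeed, one of the $m$ active sites has no fault during $[k,k+\ell)$, so it stays active. Among the $m$ consecutive subintervals of length $2m+1$, one has no fault in the box. At its end, all of $z+[-m-1,m+1]^d$ is active. Fewer than $m$ of these sites have a fault afterwards, and $z'+[-m,m]^d$ has more than $2m$ sites. This proves the claim.

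\emph{A seed appears.} Consider the event that $(z,k)$ is a seed and that $(z+[-m,m]^d)\times[k+1,k+m]$ contains no fault. It has probability at least $e^{-\Gamma N^d}/2$, and it makes $z$ good at step $k+m+1$. Among the pairs with $|z|_\infty\le n$ and $k<n$, we can find $cn^{d+1}$ for which these events are independent. Since $(d+1)\tau'>\Gamma$, one of them occurs with probability tending to one.

Applying the claim repeatedly, we find that the origin is good at some step in $(3n\ell-\ell,3n\ell]$. With probability tending to one there is no fault in $[-m,m]^d\times[3n\ell-\ell,3n\ell+m]$. In that case the origin is active at step $3n\ell+m$. So $\bbP(\eta_{t'}(0)\ge RFN)\to1$ for $t':=(3n\ell+m)T$, and $t'\le t$.

Since the dynamics starts from the minimal configuration, its law is stochastically increasing in time. Hence $\bbP(h\eta_t(0)\ge RF)\to1$, and $R$ is arbitrarily large.
\end{proof}

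\subsection{Proof of Proposition \ref{growth}}
Set $\gep=\theta/5$. It is enough to prove the following local statement.

\smallskip
\emph{For each $r_0\in[r,R]$ there is $\beta\in(1,2)$ with the following property. Let $r'<\beta r_0$ and $T\in[e^{4\gep N^d},e^{5\gep N^d}]$. The chain with ceiling $U_{\beta r_0}$, started from $[U_{r_0/\beta}]_N$, is in $\cG:=\{\xi\ge[U_{r'}]_N\}$ at time $T$ with probability at least $1-e^{-cN^d}$.}
\smallskip

Indeed, by compactness we can subdivide $[r,R]$ into finitely many segments, each contained in one of the intervals $(r_0/\beta,\beta r_0)$. We split the time $e^{\theta N^d}$ equally among them, and use monotonicity and the Markov property.

\subsubsection*{Choice of the parameters}
Apply Proposition \ref{tube} with ceiling $U_{r_0}$, with $u=U_{r_0}$ and with our $\gep$. Take the width $\delta$ small enough that also
\begin{equation}\label{deltachoice}
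V(U_{r_0})-2\delta\,|\{U_{2r_0}>0\}|>v_c .
\end{equation}
We work in $\Omega_N(0,U_{\beta r_0})$, and set
\[
B:=B_N(U_{\beta r_0},\beta\delta),\qquad\cM:=\{A(\xi)>v_cN^{d+1}\},\qquad\cI:=\cM\cap\{\xi\le[U_{r_0/\beta}]_N\}.
\]
This system is the same as the one with ceiling $U_{r_0}$, scale $\beta N$ and force $\gs=\beta$. In that description $B=B_{\beta N}(U_{r_0},\delta)$. Changing the force from $1$ to $\beta$ modifies the weights by a factor at most $e^{C(\beta-1)N^d}$, and the rates by a bounded factor. So for $\beta$ close to $1$,
\begin{equation}\label{poinc2}
\min_m\sum_{\xi\in B}w(\xi)(f(\xi)-m)^2\le e^{2\gep N^d}\cE(f)\quad\text{for all }f.
\end{equation}

We claim that there is $c_0\in(0,\gep]$ such that, for $\beta$ close enough to $1$,
\begin{equation}\label{three}
\bZ(\cM\setminus B)\le e^{-N^d(J_{r_0}+2c_0)},\qquad\bZ(B)\le e^{-N^d(J_{r_0}-c_0)},\qquad\bZ(\cI)\ge e^{-N^d(J_{r_0}+c_0)} .
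\end{equation}
A limit point of $\cM\setminus B$ lies below $U_{\beta r_0}$, at distance at least $\delta$ from it. By the Lipschitz property its volume is in $[v_c,V(U_{\beta r_0})-c\delta^{d+1}]$. As $g$ is strictly decreasing beyond $v_c$, \eqref{defg} and \eqref{UB} give the first bound, with $c_0$ independent of $\beta$.

By \eqref{deltachoice}, the limit points of $B$ have volume larger than $v_c$. Hence
\begin{equation}\label{uniquemin}
J(u)>J_{\beta r_0}\quad\text{for every limit point $u\ne U_{\beta r_0}$ of $B$,}
\end{equation}
and this gives the second bound. For the third, take $\beta<r_0/d$ and apply \eqref{LB} to $U_{r_0/\beta}$ in the system with ceiling $U_{r_0/\beta}$. The weights of the two systems differ by a factor at most $e^{C(\beta-1)N^d}$. We now fix $\beta$.

\subsubsection*{Relaxation to the new ceiling}
By monotonicity we may start the chain from $\mu_N(\cdot|\cI)$. By reversibility, its law at time $T$ is
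\[
\pi(\xi)=\frac{w(\xi)f(\xi)}{\bZ(\cI)},\qquad f:=e^{T\cL_N}\ind_\cI .
\]
In particular, at all times the law is bounded by $w/\bZ(\cI)$. We estimate the mass of three sets which cover the complement of $\cG$.

First, the limit points of $\partial\cM$ have volume $v_c$, so $J\ge\Gamma$ on them. We bound $\pi(\cM^c)$ by the expected number of jumps out of $\cM$. Since $\Gamma-J_{r_0}\ge10\gep$,
\[
\pi(\cM^c)\le T\,\#D_N\,\bZ(\partial\cM)/\bZ(\cI)\le e^{-3\gep N^d}.
\]
Second, $\pi(\cM\setminus B)\le\bZ(\cM\setminus B)/\bZ(\cI)\le e^{-c_0N^d}$.

Third, set $q:=\bZ(B\setminus\cG)/\bZ(B)$. By \eqref{contain}, $U_{\beta r_0}$ is not a limit point of $B\setminus\cG$. Thus \eqref{uniquemin} and Proposition \ref{ldp} give $q\le e^{-cN^d}$. The average of $f$ on $B$ is at most $\bZ(\cI)/\bZ(B)$, and the spectral theorem gives $\cE(f)\le\bZ(\cI)/T$. By the Cauchy--Schwarz inequality, \eqref{poinc2} and \eqref{three},
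\[
\pi(B\setminus\cG)\le q+\Big(q\,\frac{e^{2\gep N^d}\,\bZ(B)}{T\,\bZ(\cI)}\Big)^{1/2}\le q+\sqrt q .
\]
The three terms are exponentially small, which proves the local statement. \qed

\subsection{Proof of Proposition \ref{nucl}}
Choose $d<r'<r<d+1$ with $\Gamma-J_r<\theta/2$, and consider the system with ceiling $U_r$. For $u\in X$, the profiles $u_\rho:=\rho u(\cdot/\rho)\le U_{\rho r}$, $\rho\in(0,1]$, together with $0$, form a continuous path from $u$ to $0$ in $X$. With $v=V(u)$, Proposition \ref{iso} gives
\[
J(u_\rho)-J(u)=(1-\rho^{d+1})v-(1-\rho^d)W(u)\le g(\rho^{d+1}v)-g(v)\le\Gamma-J_r .
\]
For the last inequality, note that the difference is nonpositive if $v\le v_c$, and that $g(v)\ge J_r$ otherwise. It follows that $E_1\le\Gamma-J_r$, and Theorem \ref{arr} gives $\Trel^N\le e^{\theta N^d/2}$.

Set $\theta':=(\Gamma-J_{r'})/2<\theta$ and $T':=e^{\theta N^d}-e^{\theta'N^d}$. The density with respect to $\mu_N$ of the law at time $T'$ is within $e^{-T'/\Trel^N}/\min\mu_N$ of $1$, so it is at least $1/2$. Since $r<d+1$, we have $J\ge0$ on $X$ by \eqref{defg}. Proposition \ref{ldp} and \eqref{contain} then give
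\[
\mu_N\big(\xi\ge[U_{r'}]_N\big)\ge e^{-N^d(J_r+o(1))}\ge4e^{-\Gamma N^d}.
\]
By monotonicity, the chain with ceiling $U_{2R}$ is above $[U_{r'}]_N$ at time $T'$ with probability at least $2e^{-\Gamma N^d}$. We apply Proposition \ref{growth}, with the radii $r'<R$, during the remaining time $e^{\theta'N^d}$. \qed

\appendix
\section{Proof of Proposition \ref{iso}}

We adapt to graphs the classical derivation of Wulff's inequality from the Brunn--Minkowski inequality (see \cite{Gar}). Assume $u\ne0$ and let $0<\gep<\max u$. Consider the compact subsets of $\R^{d+1}$
\[
K:=\{(y,z):0\le z\le F-s^*(y)\},\qquad G:=\{(y,z):0\le z\le u(y)-\gep\}.
\]
We have $|K|=v_*$. The inequality $|G+tK|^{1/(d+1)}\ge|G|^{1/(d+1)}+t|K|^{1/(d+1)}$ gives
\[
\liminf_{t\downarrow0}\frac{|G+tK|-|G|}{t}\ge(d+1)v_*^{1/(d+1)}|G|^{d/(d+1)} .
\]
The section of $G+tK$ above $y$ is contained in $[0,q_t(y)]$, where
\[
q_t(y):=\max_{y':\,s^*(y')\le F}\big(u(y-ty')-\gep+t(F-s^*(y'))\big).
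\]
It is empty unless $y$ is within $Ct$ of the compact set $\{u\ge\gep\}$. Outside that set $q_t\le Ct$, so the points with $u(y)<\gep$ contribute $o(t)$ to the volume.

On $\{u\ge\gep\}$, the ratio $(q_t-u+\gep)/t$ is bounded. At points of differentiability of $u$, its $\limsup$ is at most
\[
\sup_{y'}\big(-\nabla u\cdot y'+F-s^*(y')\big)\le F+s(\nabla u).
\]
By Fatou's lemma and $s\ge0$, the $\liminf$ above is at most $W(u)$. Letting $\gep\to0$ proves the inequality.

If $s^*$ is differentiable at $y$, the maximum in \eqref{defU} is attained at $p=\nabla s^*(y)$. Since $s$ is even, $F+s(\nabla U)=U-y\cdot\nabla U$ almost everywhere on $\{U>0\}$. Integration by parts gives $W(U)=(d+1)v_*$. Equality for $U_r$ follows by scaling. \qed

\begin{thebibliography}{99}
\bibitem{BGW} T. Bodineau, B. Graham and M. Wouts, Metastability in the dilute Ising model, arXiv:1109.0449.
\bibitem{BCF} E. Bolthausen, T. Chiyonobu and T. Funaki, Scaling limits for weakly pinned Gaussian random fields under the presence of two possible candidates, arXiv:1406.7766.
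\bibitem{BI} E. Bolthausen and D. Ioffe, Harmonic crystal on the wall: a microscopic approach, \emph{Comm. Math. Phys.} 187 (1997).
\bibitem{CLMST} P. Caputo, E. Lubetzky, F. Martinelli, A. Sly and F. L. Toninelli, Dynamics of $(2+1)$-dimensional SOS surfaces above a wall: slow mixing induced by entropic repulsion, \emph{Ann. Probab.} 42 (2014).
\bibitem{CMT} P. Caputo, F. Martinelli and F. L. Toninelli, On the approach to equilibrium for a polymer with adsorption and repulsion, \emph{Electron. J. Probab.} 13 (2008).
\bibitem{CM} R. Cerf and F. Manzo, Nucleation and growth for the Ising model in $d$ dimensions at very low temperatures, arXiv:1102.1741.
\bibitem{CKP} H. Cohn, R. Kenyon and J. Propp, A variational principle for domino tilings, \emph{J. Amer. Math. Soc.} 14 (2001).
\bibitem{FS} T. Funaki and H. Sakagawa, Large deviations for $\nabla\varphi$ interface model and derivation of free boundary problems, \emph{Adv. Stud. Pure Math.} 39 (2004).
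\bibitem{Gar} R. J. Gardner, The Brunn--Minkowski inequality, \emph{Bull. Amer. Math. Soc.} 39 (2002).
\bibitem{HKS} R. Holley, S. Kusuoka and D. Stroock, Asymptotics of the spectral gap with applications to the theory of simulated annealing, \emph{J. Funct. Anal.} 83 (1989).
\bibitem{HS} R. Holley and D. Stroock, Simulated annealing via Sobolev inequalities, \emph{Comm. Math. Phys.} 115 (1988).
\bibitem{JS} M. Jerrum and A. Sinclair, Approximating the permanent, \emph{SIAM J. Comput.} 18 (1989).
\bibitem{KMT} A. Krieger, G. Menz and M. Tassy, Deducing a variational principle with minimal a priori assumptions, arXiv:1910.01042.
\bibitem{LT} H. Lacoin and A. Teixeira, A mathematical perspective on metastable wetting, \emph{Electron. J. Probab.} 20 (2015).
\bibitem{LY} H. Lacoin and S. Yang, Metastability for expanding bubbles on a sticky substrate, arXiv:2007.07832.
\bibitem{LPW} D. A. Levin and Y. Peres, \emph{Markov Chains and Mixing Times}, 2nd ed., American Mathematical Society, 2017.
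\bibitem{SS} R. H. Schonmann and S. B. Shlosman, Wulff droplets and the metastable relaxation of kinetic Ising models, \emph{Comm. Math. Phys.} 194 (1998).
\bibitem{She} S. Sheffield, Random surfaces, \emph{Ast\'erisque} 304 (2005).
\bibitem{Win} W. L. Winterbottom, Equilibrium shape of a small particle in contact with a foreign substrate, \emph{Acta Metall.} 15 (1967).
\end{thebibliography}

\end{document}
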